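\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Autz}{\mathrm{Aut^0}\!}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}

\title{Fano degenerations of flag varieties}
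\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14M15, 14J45, 14D06, 14J50}

\begin{abstract}
We determine all smooth Fano degenerations of all flag varieties of $\mathsf{SL}_n$. These varieties are rigid, except for the variety of point-line flags in a projective space of odd dimension (equivalently, its dual), which has exactly one nontrivial degeneration. We also construct degenerations in types $\mathsf B_3$ and $\mathsf D$ from the flag varieties with exceptional automorphism group.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety over $\C$. The group $H^0(X,T_X)$ governs its automorphisms, and $H^1(X,T_X)$ its small deformations. For a flag variety $X=G/P$ both are known: $\Autz(X)$ was determined by Demazure \cite{De77}, and $H^1(X,T_X)=0$. So a family of manifolds can only leave the isomorphism class of $X$ in the limit, and the automorphism group then becomes larger. This happens already for $\p^1\times\p^1$, unless one requires all members of the family to be Fano. The rigidity problem asks which flag varieties admit such a limit among Fano manifolds.

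In Picard number $1$ the answer comes from a series of papers by Hwang and Mok, from \cite{HM98} to \cite{HM05}. All these varieties are rigid except for the variety of lines on a quadric of dimension $5$, whose degeneration was found by Pasquier and Perrin \cite{PP10}. At the other extreme, Weber and Wi\'sniewski \cite{WW18} proved that $G/B$ is rigid, and observed that the projectivized tangent bundle of an odd-dimensional projective space is not. Li \cite{Li22} studied the simply laced case in Picard number one less than the rank, together with some further series, and proved that this degeneration is unique for $\p^3$. For a general partial flag variety the problem has, to our knowledge, remained open, even for two-step flags in $\C^n$.

The example of Weber and Wi\'sniewski has an interpretation in terms of {\em wonderful varieties}. Their automorphism groups were determined by Pezzini \cite{Pe09}, after work of Bien and Brion \cite{BB96}, \cite{Br07}. In rank $1$ there are two series, called $9\mathsf B$ and $9\mathsf C$ in \cite{Pe09}, which have a non-affine open orbit and are homogeneous under their full automorphism group. The series $9\mathsf C$ consists of the projectivized tangent bundles above. Its additional automorphisms are lifted from a flag variety with exceptional automorphism group, and they are lost in the degeneration.

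In this article we solve the rigidity problem for all flag varieties of $\mathsf{SL}_n$. We prove that {\em the varieties $9\mathsf C$ are the only ones which are not rigid, and that each of them has exactly one nontrivial degeneration}. We then show that the same construction degenerates the varieties $9\mathsf B$ and many other orthogonal flag varieties. We do not complete the classification outside type $\mathsf A$.

As in \cite{Li22}, we argue by induction on the general fibers of the contractions. These do not determine the answer, since there are many singular degenerations whose elementary contractions have the expected general fibers. We extend the tautological bundles across the limit, in the manner of Langton \cite{La75}, and use them to map the limit to a Grassmannian. The smoothness of the limit enters through its cohomology ring, where the hard Lefschetz theorem bounds the special fibers of the contractions, much as in \cite{dCM02}.

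\section{Families of flag varieties}
\subsection{Definitions}
We work over $\C$, and $\p(E)$ denotes the bundle of lines in a vector bundle $E$. Let $V=\C^n$. The flag variety $X$ of {\em type} $(d_1,\ldots,d_{k+1})$ parametrizes the flags
\[
0=U_0\subset U_1\subset\cdots\subset U_k\subset U_{k+1}=V,\qquad \dim U_i/U_{i-1}=d_i\geq 1.
\]
Its Picard number is $k$. We use the same letters for the tautological bundles. The line bundles $L_i=\det U_i^*$ generate the nef cone, and $-K_X=\sum(d_i+d_{i+1})L_i$. Replacing $V$ by $V^*$ reverses the type; we refer to this as {\em duality}.

\begin{definition}
A {\em Fano degeneration} of $X$ is the fiber $X_0$ of a smooth projective morphism $\cX\to C$ to a smooth pointed curve $(C,0)$, such that all fibers are Fano and $X_t\cong X$ for $t\neq0$. It is {\em standard} if $X_0\cong X$. We say that $X$ is {\em rigid} if all its Fano degenerations are standard.
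\end{definition}

Deformations of Fano manifolds are unobstructed, and $H^1(X,T_X)=0$. Using the Hilbert scheme of a pluri-anticanonical embedding, one sees that every member of a connected smooth family of Fano manifolds containing $X$ is a Fano degeneration of $X$.

We fix a Fano degeneration. After a finite base change and shrinking $C$, we have $\cX\setminus X_0=X\times(C\setminus\{0\})$, and the point $0$ has an equation $t$. The bundles $L_i$ extend to $\cX$. We identify the rational cohomology rings of $X$ and $X_0$. This ring is denoted by $A$ and graded by complex codimension.

Besides standard facts on rational curves, for which we refer to \cite{Ko96}, we use the following results.
\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \cite{HM98} Grassmannians are rigid.
\item \cite{Wi09} The nef cone is locally constant in a smooth family of Fano manifolds.
\item \cite[Theorem 0.2]{CMS02} A normal projective variety is a projective space if it has an irreducible unsplit family of rational curves joining two general points.
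\item \cite[Theorem 1.1]{Fu90} A projective variety of dimension $m$ with an ample line bundle $L$ such that $L^m=1$ and $h^0(L)\geq m+1$ is $\p^m$, and $L=\cO(1)$.
\end{enumerate}
\end{theorem}

\subsection{Contractions and lines}
By theorem \ref{thm:known}(2), the $L_i$ are nef on $X_0$ and their sum is ample. For $J\subseteq\{1,\ldots,k\}$, the base point free theorem shows that $\sum_{j\notin J}L_j$ is the pull-back of a relatively ample line bundle under a contraction
\[
\pi_J\colon\cX\to\cY_J
\]
over $C$. For $t\neq 0$ this map forgets the $U_j$ with $j\in J$. By Kodaira vanishing it restricts to a contraction of $X_0$ onto the central fiber of $\cY_J$, which is therefore normal. The fibers of $\pi_J$ in $X_0$ are called {\em $J$-fibers}. We write $\pi_i$ and $i$-fiber if $J=\{i\}$.

The map $\pi_J$ is smooth over a general point of the central fiber. Hence a general $J$-fiber is a Fano degeneration of the corresponding fiber in $X$. In particular, a general $i$-fiber is the Grassmannian $\Gr(d_i,d_i+d_{i+1})$.

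An {\em $i$-line} is a rational curve $\ell$ in a fiber of $\cX\to C$ such that $L_j\cdot\ell=\delta_{ij}$ for all $j$. These curves have degree $1$ for an ample line bundle, so they form proper (unsplit) families. A {\em general $i$-line} is a general line in a general $i$-fiber. It avoids any given subset of codimension at least $2$ in $X_0$.

\begin{lemma}\label{lemma:constant}
Every effective divisor on $X_0$ is linearly equivalent to a combination of the $L_i$ with non-negative integer coefficients. A rational map on $X_0$ which is constant along general $i$-lines for all $i$ is constant.
\end{lemma}
\begin{proof}
An effective divisor has non-negative degree on general $i$-lines, which gives the first assertion. For the second, general $i$-lines avoid the indeterminacy locus of the map. So the pull-back of an ample divisor has degree $0$ on all of them, and is trivial.
\end{proof}

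Let $A_J\subseteq A$ be the cohomology ring of the base of $\pi_J$ for $t\neq0$, and let $\phi_J$ be the dimension of the general fiber. The classes in $A_J$ need not come from the central fiber of $\cY_J$, which may be singular.

\begin{lemma}\label{lemma:lefschetz}
Let $Z\subseteq X_0$ be an irreducible subvariety of codimension $c$. Suppose that the general fiber of $Z\to\pi_J(Z)$ has dimension $\phi_J+r$. Then $r\leq c$. If $r=c$, then $[Z]\in A_J$.
\end{lemma}
\begin{proof}
Let $m=\dim X-\phi_J$ and $L=\sum_{j\notin J}L_j$. The variety $\pi_J(Z)$ has dimension $w=m-c-r$, so $L^{w+1}[Z]=0$. The ring $A$ is free over $A_J$, with a homogeneous basis consisting of $f_0=1$ and elements $f_i$ of positive degree. Write $[Z]=\sum y_if_i$. Then $L^{w+1}y_i=0$ for all $i$. By the hard Lefschetz theorem on the base for $t\neq 0$, we have $y_i=0$ if $2\deg y_i+w+1\leq m$, that is if $2\deg y_i<c+r$. Now $\deg y_i=c-\deg f_i$ and $[Z]\neq0$, and both assertions follow.
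\end{proof}

\subsection{Bundles and lattices}
\begin{lemma}\label{lemma:bundle}
Let $J=\{i,i+1,\ldots,j\}$, and suppose that the general $J$-fiber is standard. Let $\Omega\subseteq\cY_J$ be the open set of smooth points whose fiber has dimension $\phi_J$.
\begin{enumerate}
\item Over $\Omega$, the map $\pi_J$ is the flag bundle of a vector bundle extending $U_{j+1}/U_{i-1}$. This extension is unique up to multiplication by a power of $t$.
\item The complement of $\pi_J^{-1}(\Omega)$ has codimension at least $2$ in $X_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over $\Omega$ the map $\pi_J$ is flat, because it is an equidimensional map of smooth varieties. Outside a subset of codimension at least $2$ in $\Omega$, its fibers are isomorphic to a fixed flag variety $F$. Locally on $\Omega$, a high power of a relatively ample line bundle gives a morphism to a Hilbert scheme. Outside that subset, it takes values in the orbit of $F$ under the projective linear group. This orbit is affine, since the stabilizer is reductive. By Hartogs' theorem the morphism takes all its values in the orbit. So $\pi_J$ is a bundle with fiber $F$ over $\Omega$.

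For $t\neq0$ it is the flag bundle of $U_{j+1}/U_{i-1}$. As $\Omega$ is smooth, its structure group reduces to the projective linear group and its Brauer class vanishes. So it is the flag bundle of a vector bundle, which is determined up to a twist by a line bundle. This proves (1).

The central fiber of $\cY_J$ is a normal Cartier divisor, so the complement of $\Omega$ has codimension at least $2$ in it. A divisor $\Gamma\subset X_0$ lying over this complement misses the general $J$-fiber. Its class is then a non-zero, non-negative combination of the $L_l$ with $l\notin J$. In the notation of the previous proof, $\Gamma\cdot L^{m-1}\neq0$. Thus $\pi_J(\Gamma)$ has dimension at least $m-1$, a contradiction.
\end{proof}

Let $O$ be the local ring of $\cX$ at the generic point of $X_0$. A {\em lattice} in a vector bundle on $\cX\setminus X_0$ is an $O$-lattice in its generic stalk. It determines a reflexive extension to $\cX$, which we denote by the same letter. A subscript $0$ denotes the restriction to $X_0$. A homomorphism of bundles which preserves given lattices extends to $\cX$.

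A reflexive sheaf on $\cX$ is locally free outside codimension $3$. So a lattice is locally free along a general $j$-line, and its degree there is the same as on $X$. For $U_i/U_{i-1}$ this degree is $-1$ if $i=j$, it is $1$ if $i=j+1$, and it is $0$ otherwise.

Lemma \ref{lemma:bundle} applied to $\pi_i$ gives a lattice $\cB_i$ in $U_{i+1}/U_{i-1}$. It induces lattices $\cS_i$ in $U_i/U_{i-1}$ and $\cR_i$ in $U_{i+1}/U_i$. The relative tangent sheaf of $\pi_i$ is $\Hom(\cS_i,\cR_i)$. Notice that $\cR_i$ and $\cS_{i+1}$ are two lattices in the same bundle, and a priori they are unrelated. For $k\geq 2$ we will consider the following condition:
\begin{equation}\tag{$*$}\label{eq:star}
\text{$\cS_1$ is trivial on general $2$-lines, and $\cR_2$ is trivial on general $1$-lines.}
\end{equation}

\begin{lemma}\label{lemma:splitting}
If $|i-j|\geq2$, then $\cS_i$ and $\cR_i$ are trivial on general $j$-lines. Condition \eqref{eq:star} holds if $d_2\geq2$, and also if the general $\{1,2\}$-fiber is standard.
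\end{lemma}
\begin{proof}
Let $i\neq j$, and let $\ell$ be a general $j$-line. The map $\pi_j$ contracts $\ell$ and is finite on $i$-fibers. Its differential therefore gives a generically injective map from $\Hom(\cS_i,\cR_i)|_\ell$ to a trivial bundle. So the degree of every summand of $\cR_i|_\ell$ is at most the degree of every summand of $\cS_i|_\ell$. If $|i-j|\geq2$, both bundles have degree $0$, hence both are trivial.

Suppose $d_2\geq2$. On a general $2$-line, $\cR_1$ has degree $-1$ and rank $d_2$, so it has a summand of non-negative degree. Then all summands of $\cS_1$ have non-negative degree, and $\cS_1$ is trivial. The assertion on $\cR_2$ is proved in the same way.

If the general $\{1,2\}$-fiber is standard, then by lemma \ref{lemma:bundle} both $\cS_1$ and $\cR_2$ restrict to tautological bundles on it, and \eqref{eq:star} follows.
\end{proof}

\section{Rigidity}
\subsection{Main theorem}
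Let $n\geq4$ be even. A symplectic form on $V$ gives an exact sequence on $\p(V)$:
\[
0\to N\to V/U_1\to\cO(1)\to0,
\]
where $N=U_1^\perp/U_1$ is the null correlation bundle. The flag variety of type $(1,1,n-2)$ is $\p(V/U_1)$. We set
\[
X^\flat_n=\p\bigl(N\oplus\cO(1)\bigr).
\]
This is a non-standard Fano degeneration of $\p(V/U_1)$, by \cite{WW18} or by proposition \ref{prop:examples} below. Our main result is that there are no others.

\begin{theorem}\label{thm:main}
Let $X$ be a flag variety of $\mathsf{SL}_n$. Then $X$ is rigid, unless $n\geq4$ is even and $X$ has type $(1,1,n-2)$ or $(n-2,1,1)$. In these cases every non-standard Fano degeneration of $X$ is isomorphic to $X_n^\flat$.
\end{theorem}

The case $k=1$ is theorem \ref{thm:known}(1), so from now on $k\geq2$. We put $a=d_1$ and $b=n-a$, and denote by
\[
q\colon\cX\to\cY
\]
the contraction $\pi_{\{2,\ldots,k\}}$. Thus $Y_t=\Gr(a,V)$ for $t\neq0$, while $Y_0$ is only known to be normal. We say that $\cY$ is {\em trivial} if it is isomorphic to $\Gr(a,V)\times C$ near $0$. By theorem \ref{thm:known}(4), $\cY$ is trivial if $a=1$.

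In subsection \ref{ssect:trivial} we classify the degenerations for which $\cY$ is trivial and the general fiber of $q$ is standard. In subsection \ref{ssect:map} we give a criterion for $\cY$ to be trivial. The theorem is then proved in subsections \ref{ssect:rank2} and \ref{ssect:highrank}.

\subsection{Flag bundles over a Grassmannian}\label{ssect:trivial}
\begin{lemma}\label{lemma:quotient}
Let $\cG$ be a vector bundle of rank $b$ on $\Gr(a,V)$, whose restriction to every line has only summands of non-negative degree. Suppose that $\cG$ has a torsion-free quotient of rank $\rho\geq1$ with $c_1=0$. Then this quotient is a quotient bundle, and $c_j(\cG)$ vanishes for $j>b-\rho$ on every linear subspace of $\Gr(a,V)$.
\end{lemma}
\begin{proof}
The quotient defines a non-zero map $\bigwedge^\rho\cG\to\cO$. On any line this map is either zero or nowhere zero. Any two points are joined by a chain of lines, so it is nowhere zero. Hence the quotient is locally free. It is trivial on all lines, and so it is trivial on linear subspaces \cite[I, Theorem 3.2.1]{OSS80}.
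\end{proof}

\begin{proposition}\label{prop:trivial}
Suppose that $\cY$ is trivial, that the general fiber of $q$ in $X_0$ is standard, and that $X_0$ is not standard. Then $k=2$, $d_2=1$, and $\cR_2$ is not trivial on general $1$-lines. If moreover $a=1$, then $n$ is even and $X_0\cong X^\flat_n$.
\end{proposition}
\begin{proof}
Put $J=\{2,\ldots,k\}$. As $\cY$ is trivial, the classes in $A_J$ are pulled back from $Y_0$. Those of positive degree therefore vanish on every fiber of $q$. The ring $A$ is spanned over $A_J$ by classes of degree at most $\phi_J$, so the $(\phi_J+1)$-st power of an ample class vanishes on every fiber. Thus $q$ is equidimensional.

By lemma \ref{lemma:bundle}, $\cX$ is the flag bundle of a vector bundle $\cQ$ on $\cY$, which agrees with the tautological quotient $Q=V/U_1$ for $t\neq0$. In particular $c(\cQ_0)=c(Q)$. Multiplying the identification by a power of $t$, we obtain $\theta\colon\cQ\to Q$ with $\theta_0\neq0$. The determinant of $\theta_0$ is a constant, and it is zero because $X_0$ is not standard.

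Let $e_1\geq\cdots\geq e_b$ be the splitting type of $\cQ_0$ on a line, so that $\sum e_i=1$. The summands of largest degree define a lift of this line to $X_0$. Since $L_j$ is nef, we get
\begin{equation}\label{eq:nef}
e_1+\cdots+e_r\leq1\qquad\text{for } r=\dim U_j/U_1,\quad 2\leq j\leq k.
\end{equation}

Suppose that one of these numbers $r$ is at least $2$. As $r<b$, the inequality forces the splitting type $(1,0,\ldots,0)$ on every line. The image of $\theta_0$ has $c_1\geq0$, being a quotient of $\cQ_0$. It has $c_1\leq0$, being a subsheaf of smaller rank of the stable bundle $Q$, which has $c_1=1$. By lemma \ref{lemma:quotient}, $c_b(Q)$ vanishes on linear subspaces. But $\Gr(a,V)$ contains a linear $\p^b$ on which $Q$ is $T_{\p^b}(-1)$, a contradiction.

Therefore $k=2$ and $d_2=1$. So $X_0=\p(\cQ_0)$, and \eqref{eq:nef} says that $\cQ_0^*(1)$ has only summands of non-negative degree on lines. Let $K=\ker\theta_0$, of rank $\kappa$ with $1\leq\kappa<b$.

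Let $[v]$ be a general point of $X_0$, lying over $y=[U]$. By continuity from $t\neq0$, the map $q$ sends the $1$-fiber through $[v]$ isomorphically onto $\Gr(a,U+\theta_0v)$. Take a general $1$-line through $[v]$, with image $m$. The $1$-lines over $m$ correspond to the subbundles $\cO(1)\subset\cQ_0|_m$. For general $w\in K_y$, the $1$-fiber through $[v+w]$ has the same image as the one through $[v]$, so it also contains a line over $m$. Hence the sum $P\subseteq\cQ_0|_m$ of the summands of degree $1$ satisfies $P_y\supseteq K_y\oplus\C v$.

Now $\theta_0$ maps $P$ to the summand $\cO(1)$ of $Q|_m$ by a constant linear form. It follows that $K|_m\cong\cO(1)^\kappa$. As $m$ avoids any given subset of codimension $2$, we obtain $c_1(K)=\kappa$. Moreover, the restriction of $\cR_2$ to our $1$-line is $\cQ_0|_m/\cO(1)$, which has a summand $\cO(1)$. This proves the first assertion.

Suppose that $a=1$, so $Y_0=\p^b$. The image of $\cQ_0^*(1)\to K^*(1)$ has rank $\kappa$ and $c_1=0$, so lemma \ref{lemma:quotient} applies to it. The total Chern class of $\cQ_0^*(1)$ is $(1+h)^{b+1}/(1+2h)$, where $h$ is the hyperplane class. Its last two coefficients satisfy
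\[
c_b=\tfrac12\bigl(1+(-1)^b\bigr),\qquad c_b+2c_{b-1}=b+1.
\]
So $b$ is odd, $\kappa=1$, and $K\cong\cO(1)$ is a subbundle of $\cQ_0$.

The bundle $\cQ_0/K$ has $c_1=0$ and embeds in $Q$ as a subsheaf of corank $1$. By stability it is saturated in codimension $1$, hence saturated. So it is the kernel of a surjection $Q\to I(1)$, where $I$ is the ideal of a subscheme of codimension at least $2$. Comparing Chern classes gives $c(I(1))=1+h$, so this subscheme is empty. The map $Q\to\cO(1)$ is then given by a non-degenerate skew form, and $\cQ_0/K\cong N$. Finally $H^1(N^*(1))=0$, so $\cQ_0\cong N\oplus\cO(1)$.
\end{proof}

\subsection{A map to the Grassmannian}\label{ssect:map}
In this subsection we write $\cU=\cS_1$ and $\cE=\cR_1$. Let $R$ be the local ring of $C$ at $0$, and let $O'$ be the local ring of $\cY$ at the generic point of $Y_0$.

\begin{lemma}\label{lemma:map}
Suppose that $\cU$ is trivial on general $2$-lines. Then there is an $R$-lattice $\Lambda\subset V\otimes\C(C)$ such that $\cU=U_1\cap(\Lambda\otimes O)$. The resulting rational map
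\[
f\colon\cX\dashrightarrow\Gr(a,\Lambda)
\]
is defined by sections of $L_1$ whose base locus has codimension at least $2$ in $X_0$. The subspaces $f(x)$, for $x\in X_0$ general, span $\Lambda_0=\Lambda/t\Lambda$.
\end{lemma}
\begin{proof}
Let $\Lambda^*$ be the module of sections of $\cU^*$ over $R$. It is a lattice in $V^*\otimes\C(C)$, and $\Lambda_0^*$ embeds in the space of sections of the torsion-free sheaf $\cU_0^*$. We claim that it generates $\cU_0^*$ at a general point $x$.

Suppose not, and consider the kernel of the evaluation at $x$, a non-zero subspace of $\Lambda_0^*$. It is constant along general $j$-lines for $j\geq2$, because $\cU$ is trivial there (lemma \ref{lemma:splitting}). On a general $1$-fiber $\cU_0$ is the tautological bundle. So $\Lambda_0^*$ restricts to a space of sections of dimension less than $a$, on which the evaluation at a general point is injective. Hence the kernel is also constant along general $1$-lines. By lemma \ref{lemma:constant} it is constant, which is absurd.

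The claim gives the formula for $\cU$. The subspaces $f(x)$ span $\Lambda_0$ because $\Lambda_0^*$ embeds in the sections of $\cU_0^*$. In particular $f$ is not constant on $X_0$. By lemma \ref{lemma:constant}, a fixed divisor of the Pl\"ucker coordinates would have class $L_1$ and would make $f$ constant. So there is no fixed divisor.
\end{proof}

Under the hypothesis of the lemma, $f$ factors through $\cY$, and $\cU$ comes from an $O'$-lattice $\cU'$. Since $\pi_{1*}\cU^*=\cB_1^*$ generically along the central fiber, we have $\cB_1\subseteq\Lambda\otimes O$. For general $x\in X_0$, let $B(x)\subseteq\Lambda_0$ be the image of the fiber of $\cB_1$. It contains $f(x)$ and is constant along general $1$-fibers.

Let $M$ be the $O'$-lattice in $V/U_1$ dual to the stalk of $q_*\cE^*$. We have inclusions
\[
\cE\subseteq M\otimes O,\qquad \chi\colon M\to(\Lambda\otimes O')/\cU'.
\]
By construction, the images of the fibers $\cE_0(x)$ span $M_0$ as $x$ varies in a general fiber of $q$. The image of $\cE_0(x)$ under $\chi_0$ is $B(x)/f(x)$.

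The differential of $q$ maps $\Hom(\cU,\cE)$ to $q^*T_{\cY/C}$. Taking duals and direct images, we see that it factors through a map of $O'$-lattices
\begin{equation}\label{eq:psi}
\psi\colon\Hom(\cU',M)\to T_{\cY/C},\qquad\text{with}\quad df\circ\psi=\mathrm{id}\otimes\chi.
\end{equation}
The last identity holds because it holds for $t\neq0$.

\begin{proposition}\label{prop:base}
Suppose that the general fiber of $q$ in $X_0$ is standard, and that \eqref{eq:star} holds. Then $\cY$ is trivial.
\end{proposition}
\begin{proof}
We may assume that $a\geq2$. Let $\cM$ be the reflexive sheaf on $\cX$ given by the lattice $M\otimes O$, and let $\ell$ be a general $1$-line.

{\em Step 1: $\cE\to\cM$ is a subbundle along $\ell$.} Otherwise $\cE_0\to\cM_0$ fails to be injective on the fibers along a subvariety $\Gamma$ of codimension at most $1$ in a general $1$-fiber. Embed $\cY$ in a projective space. The differential of $q$ on the $1$-fiber factors through $\Hom(\cU,\cM)$, so at a general point of $\Gamma$ its kernel has dimension at least $a\geq2$. This kernel meets the tangent space of $\Gamma$ non-trivially. That is impossible, because $q$ is finite on $\Gamma$.

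{\em Step 2: $\cM/\cE$ is trivial on $\ell$.} By lemma \ref{lemma:bundle}, near $\ell$ the map $q$ is the flag bundle of a vector bundle $\cQ$ extending $V/U_1$. The quotient of $\cQ$ extending $V/U_2$ is filtered by $\cR_2,\ldots,\cR_k$, up to powers of $t$. It is trivial on $\ell$, by \eqref{eq:star} and lemma \ref{lemma:splitting}. So it is enough to show that $\cM/\cE$ is the same lattice in $V/U_2$, up to a power of $t$.

Choose an $O'$-basis $e_1,\ldots,e_b$ of $\cQ$ such that the vectors $e_l'=t^{m_l}e_l$ form a basis of $M$, with $m_1\geq\cdots\geq m_b$. Put $d=d_2$. At the generic point of $X_0$, the space $U_2/U_1$ has a basis $e_j+\sum_{l>d}x_{lj}e_l$, for $j\leq d$, with $x_{lj}\in O$. By step 1 the lattice $\cE$ is its intersection with $M\otimes O$. So $\cE$ has the basis
\[
e_j'+\sum_{l>d}x_{lj}\,t^{m_j-m_l}e_l',\qquad j\leq d.
\]
The fibers of $\cE_0$ span $M_0$, and this forces $m_d=m_{d+1}=\cdots=m_b$. Hence $\cM/\cE$ has the basis $t^{m_d}e_l$ for $l>d$, as required.

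{\em Step 3: $\chi_0$ is surjective.} For general $x\in X_0$, let $D(x)\subseteq\Lambda_0$ be the preimage of $\chi_0(M_0)\subseteq\Lambda_0/f(x)$. It depends only on $q(x)$. Along $\ell$ the map $f$ is regular and $B(x)=B$ is constant. So $\chi$ induces a map of vector bundles
\[
(\cM/\cE)|_\ell\to(\Lambda_0/B)\otimes\cO_\ell,
\]
whose image at a general point is $D(x)/B$. Both bundles are trivial, so $D(x)$ is constant along $\ell$. By lemma \ref{lemma:constant} it is constant on $X_0$. It contains every $f(x)$, hence it is $\Lambda_0$.

By \eqref{eq:psi}, $f$ now maps $Y_0$ dominantly to $\Gr(a,\Lambda_0)$. So the birational map $\cY\dashrightarrow\Gr(a,\Lambda)$ is an isomorphism in codimension $1$. Both sides are normal and $L_1$ is relatively ample on both, so it is an isomorphism.
\end{proof}

\subsection{Picard number 2}\label{ssect:rank2}
Let $k=2$. If $d_2\geq2$, condition \eqref{eq:star} holds by lemma \ref{lemma:splitting}. So we consider the type $(a,1,s)$, where the general $1$-fiber is $\p^a$ and the general $2$-fiber is $\p^s$.

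\begin{lemma}\label{lemma:jump}
Let $X$ have type $(a,1,s)$, and suppose that $\cR_2$ is not trivial on general $1$-lines. Then $s>a$. Moreover, there is an irreducible subvariety $Z\subset X_0$ of codimension $c\geq1$ which dominates $Y_0$ and has the following properties, for general $z\in Z$.
\begin{enumerate}
\item The $1$-fiber through $z$ has a unique irreducible component $S$ containing $z$. Its normalization is $\p^{a+c}$, on which $L_1$ is the hyperplane class $h$.
\item A general line of $S$ is a limit of $1$-lines of $X_t$, for $t\neq0$.
\item The pull-back of $c_i(U_2)$ to $\p^{a+c}$ vanishes for $1\leq i\leq a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H_0$ be the closure of the family of general $1$-lines. Its dimension is $\dim X+a-2$, which is also the dimension of the family of lines in $\Gr(a,V)$.

On a general $\ell\in H_0$ the line bundle $\cS_2$ has degree $1$, and $\cR_2$ has a summand of positive degree. So $\Hom(\cS_2,\cR_2)|_\ell$ has a non-zero section. This is an infinitesimal deformation of $\ell$ which is killed by $dq$. As $\ell$ is free, generic smoothness shows that the map $\ell\mapsto q(\ell)$ has fibers of positive dimension on $H_0$. Hence the curves $q(\ell)$ through a general point $y\in Y_0$ form a family of dimension less than $n-2$.

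On the other hand, the lines of $Y_t$ through a point $y_t$ form a family of dimension $n-2$. As $y_t$ tends to $y$, the limit family has the same dimension, and each of its members is the image of a $1$-line of $X_0$. So the family of $1$-lines of $X_0$ has an irreducible component $H\neq H_0$ whose locus $Z$ dominates $Y_0$. All $1$-lines through a general point of $X_0$ belong to $H_0$, so $Z$ has codimension $c\geq1$.

A $1$-line has anticanonical degree $a+1$, whence $\dim H\geq\dim X+a-2$. The members of $H$ through a general $z\in Z$ therefore form a family of dimension at least $a+c-1$. By bend and break, they sweep out a subvariety of dimension at least $a+c$, which lies in a fiber of $Z\to\pi_1(Z)$. Lemma \ref{lemma:lefschetz} shows that all these inequalities are equalities, and that $[Z]\in A_{\{1\}}$.

Let $S$ be the component through $z$ of the fiber of $Z\to\pi_1(Z)$. It has dimension $a+c$ and is swept out by the members of $H$ through $z$. By theorem \ref{thm:known}(3) its normalization is $\p^{a+c}$, and $L_1=h$ because these curves have degree $1$. As $z$ is general, any component of the whole $1$-fiber which contains $z$ contains $S$. If it were larger than $S$, such components would sweep out a subvariety containing $Z$ and contradicting lemma \ref{lemma:lefschetz}. This proves (1).

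The deformations in $\cX$ of a member of $H$ have dimension at least $\dim X+a-1>\dim H$. This proves (2).

The components of a general fiber of $Z\to\pi_1(Z)$ are homologous to each other, since $Z$ is irreducible. So $[S]$ is a multiple of $L_2^w[Z]$, where $w=\dim\pi_1(Z)$. Thus $[S]$ belongs to $A_{\{1\}}$, the cohomology ring of $\Gr(a+1,V)$, and there it is the class of a cycle of dimension $c$. Consequently the homomorphism
\[
A_{\{1\}}\to H^*(\p^{a+c},\Q)=\Q[h]/(h^{a+c+1})
\]
vanishes in all degrees greater than $c$. If it were non-zero in a degree $i$ with $1\leq i\leq a$, then by taking powers it would be non-zero in one of the degrees $c+1,\ldots,c+a$. This proves (3).

On $\p^{a+c}$ we have $c_1(U_2/U_1)=L_1-L_2=h$, so $c(U_2)=c(U_1)(1+h)$. From (3) we obtain
\begin{equation}\label{eq:chern}
c_i(U_1)=(-h)^i\quad\text{for }i\leq a,\qquad c_{a+1}(U_2)=(-1)^ah^{a+1}\neq0.
\end{equation}
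Since $c(U_2)\,c(V/U_2)=1$, it follows that $c_{a+1}(V/U_2)\neq0$. Hence $s\geq a+1$.
\end{proof}

\begin{proposition}\label{prop:jump}
Let $X$ have type $(a,1,s)$ with $a\geq2$. Then $\cR_2$ is trivial on general $1$-lines.
\end{proposition}
\begin{proof}
Suppose not, and let $Z$, $z$ and $S$ be as in lemma \ref{lemma:jump}. Then $s>a$. By the dual of that lemma, $\cS_1$ is trivial on general $2$-lines. So the map $f$ and the maps $\chi$, $\psi$ of subsection \ref{ssect:map} are defined.

We evaluate them at $y=q(z)$, which is a general point of $Y_0$, and we put $U=f(y)$. Since $\cE$ has rank $1$, it is the tautological line bundle on the general $2$-fiber, and $q^{-1}(y)=\p(M_0)$. At a general point $[v]\in\p(M_0)$, the tangent space of the $1$-fiber is $U^*\otimes v$, and $dq$ is given on it by $\psi_0$.

The map $\chi_0$ has rank at least $2$. Otherwise $B(x)$ would be constant along general $2$-lines as well as general $1$-lines. It would then be equal to $\Lambda_0$, although its dimension is at most $a+1<n$.

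The map $q$ is finite on $S$, and $z$ is general in $S$. So $q|_S$ is an immersion at $z$. Write $z=[v_0]$. We claim that
\[
\psi_0(u\otimes v_0)=0\qquad\text{for some non-zero }u\in U^*.
\]
Suppose that $\psi_0$ is injective on $U^*\otimes v_0$. Then every limit of $1$-lines through $z$ has its tangent direction in $\psi_0(U^*\otimes v_0)$, after projection to $Y_0$. This space has dimension $a<\dim S$, which contradicts lemma \ref{lemma:jump}(2). The claim follows.

Take a general $v\in M_0$, and consider the $1$-line through $[v_0+\varepsilon v]$ with tangent vector $u\otimes(v_0+\varepsilon v)$. Its image in $Y_0$ has tangent direction $\psi_0(u\otimes v)$ at $y$, independently of $\varepsilon$. As $\varepsilon\to0$ we obtain a $1$-line through $z$, which is a line of $S$ by lemma \ref{lemma:jump}(1). Therefore $dq(T_zS)$ contains $\psi_0(u\otimes M_0)$. By \eqref{eq:psi},
\[
df(T_zS)\supseteq u\otimes\chi_0(M_0).
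\]

On $\p^{a+c}$ the map $f$ is given by linear forms. So its image is a linear subspace of $\Gr(a,\Lambda_0)$, whose tangent space contains $u\otimes\chi_0(M_0)$. As $\chi_0$ has rank at least $2$, this linear subspace has dimension at least $2$ and consists of $a$-planes containing the fixed $(a-1)$-plane $\ker u$. In particular, a general plane $\Pi\subset\p^{a+c}$ avoids the base locus of $f$. The sheaf $\cU$ is locally free along the image of $\Pi$, and its pull-back to $\Pi$ is an extension of $\cO(-1)$ by $\cO^{a-1}$. Hence $c_2(\cU)\cdot\Pi=0$.

But $c_2(\cU)$ is a class on $\cX$ which restricts to $c_2(U_1)$ on $X_t$, and therefore also on $X_0$. Since $a\geq2$, equation \eqref{eq:chern} gives $c_2(\cU)\cdot\Pi=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main} for $k=2$]
The general fiber of $q$ is a Grassmannian. By duality we may assume that either $d_1=1$, or $d_1,d_3\geq2$.

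If $d_1=1$ then $\cY$ is trivial, and proposition \ref{prop:trivial} gives the result. If $d_1,d_3\geq2$ then \eqref{eq:star} holds: this is lemma \ref{lemma:splitting} when $d_2\geq2$, and proposition \ref{prop:jump} together with its dual when $d_2=1$. So $\cY$ is trivial by proposition \ref{prop:base}, and $X_0$ is standard by proposition \ref{prop:trivial}.
\end{proof}

\subsection{Higher Picard number}\label{ssect:highrank}
The one obstacle to an induction is that $X_n^\flat$ might occur as a general fiber. The essential case is the following.

\begin{lemma}\label{lemma:three}
If $X$ has type $(d,1,1,e)$, then the general $\{2,3\}$-fiber is standard.
\end{lemma}
\begin{proof}
Suppose not. By the case $k=2$, the number $e$ is even and the general $\{2,3\}$-fiber is $\p(N\oplus\cO(1))$ over $\p^{e+1}$. It contains the section $S=\p(\cO(1))\cong\p^{e+1}$, which is its only $2$-fiber of dimension greater than $1$. On $S$ we have
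\[
L_1=L_3=0,\qquad L_2=h,\qquad c(U_1)=1,\qquad c(U_3)=1-h^2.
\]
Let $Z$ be the closure of the union of these sections. It is irreducible of codimension $e$, and $\pi_2(Z)$ has dimension $w=\dim\Gr(d,V)=d(e+2)$.

Let $\nu$ be the dimension of $\pi_{\{1,2\}}(Z)$, and put $i=w-\nu$. The general fiber of $Z\to\pi_{\{1,2\}}(Z)$ has dimension $e+1+i$. The class $L_1$ is ample on its image under $\pi_2$, which has dimension $i$. Hence
\begin{equation}\label{eq:three}
L_1^iL_3^\nu[Z]=m[S]\quad\text{with }m>0,\qquad L_3^{\nu+1}[Z]=0.
\end{equation}

We now compute in $A$. Let $p\colon X\to\Gr(d+2,V)$ be the projection. Its fibers have dimension $2d+1$, and its base has dimension $(d+2)e$. Put $\sigma=p_*(L_2[S])$. Then $c_1(U_3)\sigma=0$, and $c_2(U_3)^{e/2}\sigma$ has degree $\pm1$.

The class $\eta=p_*(L_2L_1^i[Z])$ has degree $e+i-2d$. By \eqref{eq:three} it satisfies $L_3^\nu\eta=m\sigma\neq0$ and $L_3^{\nu+1}\eta=0$. The hard Lefschetz theorem gives
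\[
2(e+i-2d)+\nu+1>(d+2)e,
\]
that is $i\geq2d$. Apply lemma \ref{lemma:lefschetz} to $Z$ and $J=\{1,2\}$, where $c=e$ and $r=e+i-2d$. We find that $i=2d$ and $[Z]=p^*\zeta$ for some class $\zeta$. Setting $\zeta'=L_3^\nu\zeta$, we have
\[
L_1^{2d}\,p^*\zeta'=m[S].
\]
Multiplying by $L_2$ and applying $p_*$ shows that $\zeta'$ is a non-zero multiple of $\sigma$. Multiplying instead by $L_2L_1^2$, and using $L_1[S]=0$, we obtain
\begin{equation}\label{eq:four}
p_*(L_2L_1^{2d+2})\,\sigma=0.
\end{equation}

Let $g\colon\Gr(d,U_3)\to\Gr(d+2,V)$ be the Grassmann bundle. Then $p_*(L_2L_1^{2d+2})=g_*(L_1^{2d+2})$. Modulo $c_1(U_3)$, the class $L_1$ is the first Chern class of the quotient bundle $U_3/U_1$ of rank $2$. By Pieri's rule and the push-forward formula for Schur classes \cite[Example 14.2.2]{Fu98},
\[
g_*(L_1^{2d+2})\equiv\bigl(f^{(d+1,d+1)}-f^{(d+2,d)}\bigr)\,c_2(U_3)\pmod{c_1(U_3)}.
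\]
Here $f^\lambda$ is the number of standard tableaux of shape $\lambda$. The coefficient equals
\[
\binom{2d+2}{d}\Bigl(\frac1{d+1}-\frac3{d+3}\Bigr),
\]
which is not zero since $d\geq1$. So \eqref{eq:four} gives $c_2(U_3)\sigma=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main} for $k\geq3$]
We show by induction on $k$ that $X_0$ is standard.

Suppose first that the general $\{1,2\}$-fiber and the general $\{2,\ldots,k\}$-fiber are standard. Then \eqref{eq:star} holds by lemma \ref{lemma:splitting}, the family $\cY$ is trivial by proposition \ref{prop:base}, and $X_0$ is standard by proposition \ref{prop:trivial}.

If $k\geq4$, these assumptions hold. Indeed, the general $\{1,2,3\}$-fiber and the general $\{2,\ldots,k\}$-fiber are standard by induction, and a general $\{1,2\}$-fiber lies in a general $\{1,2,3\}$-fiber.

Let $k=3$. By duality it remains to treat the case where the general $\{2,3\}$-fiber is not standard. By the case $k=2$ and lemma \ref{lemma:three}, the type is $(d,e,1,1)$ with $e$ even. We pass to the dual type $(1,1,e,d)$. Now $a=1$, so $\cY$ is trivial. The general fiber of $q$ is a degeneration of the flag variety of type $(1,e,d)$, which is rigid because $e\geq2$. Proposition \ref{prop:trivial} shows that $X_0$ is standard.
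\end{proof}

\section{Automorphisms and other types}
\subsection{Automorphism groups in families}
\begin{corollary}
Let $X'$ belong to a connected smooth family of Fano manifolds which contains a flag variety $X$ of $\mathsf{SL}_n$, where $n\geq 2$. Then either $X'\cong X$ and $\Autz(X')=\mathsf{PSL}_n$, or $X'\cong X_n^\flat$. In the second case $\Autz(X')$ is a non-reductive group of dimension $n^2$, with semisimple quotient $\mathsf{PSp}_n$.
\end{corollary}
\begin{proof}
By theorem \ref{thm:main} and \cite{De77}, only the group of $X_n^\flat$ needs to be computed. By Blanchard's lemma it acts on $\p(V)$. Its image preserves the isomorphism class of $N$, so it is $\mathsf{PSp}_n$. The kernel is the automorphism group of $N\oplus\cO(1)$ modulo scalars, namely $H^0(N^*(1))\rtimes\C^\times$. The dimension is therefore $\binom{n+1}2+\binom n2=n^2$.
\end{proof}

\subsection{Degenerations from exceptional flag varieties}
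Demazure \cite{De77} found three kinds of flag varieties of simple groups whose automorphism group is larger than expected:
\begin{itemize}
\item[-] $\p^{2m-1}$ under $\mathsf{Sp}_{2m}$,
\item[-] the spinor variety under $\mathsf{SO}_{2r+1}$,
\item[-] the quadric of dimension $5$ under $\mathsf G_2$.
\end{itemize}
Each of them gives rise to Fano degenerations. We write $P_I$ for the parabolic subgroup whose character group is generated by the fundamental weights $\omega_i$ with $i\in I$, in the numbering of Bourbaki.

\begin{proposition}\label{prop:examples}
The following flag varieties have a non-standard Fano degeneration:
\begin{enumerate}
\item $\mathsf A_{2m-1}/P_{\{1,2\}}$, for $m\geq2$;
\item $\mathsf D_{r+1}/P_{J\cup\{r+1\}}$, for $r\geq2$ and every non-empty $J\subseteq\{1,\ldots,r-1\}$;
\item $\mathsf B_3/P_{\{1,3\}}$.
\end{enumerate}
\end{proposition}
\begin{proof}
In each case $X$ is the bundle of flags $(F_j)_{j\in J}$, with $\dim F_j=j$, in a homogeneous subbundle $E\subset W\otimes\cO_Y$. The nef cone of $X$ is generated by $\cO_Y(1)$ and the bundles $\det F_j^*$. Moreover, there is a linear form on $W$ which does not vanish on any fiber of $E$. The data are as follows.
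\begin{enumerate}
\item Here $Y=\p^{2m-1}$, $W=\bigwedge^2\C^{2m}$, $E=U_1\wedge\C^{2m}$ and $J=\{1\}$. The linear form is a symplectic form.
\item Here $Y$ is the spinor variety, $W=\C^{2r+2}$, and $E$ is the tautological bundle. The linear form is the product with a non-isotropic vector.
\item Here $Y$ is the quadric of dimension $5$, $W$ is the spin representation, $E$ is the spinor bundle of rank $4$, and $J=\{1\}$. The linear form is the product with a non-isotropic spinor.
\end{enumerate}
In the last two cases the fibers of $E$ are maximal isotropic subspaces of $W$, so none of them is orthogonal to a non-isotropic vector.

We obtain an exact sequence $0\to E'\to E\to\cO_Y\to0$. Multiplying its class by $t$ degenerates $E$ to $E'\oplus\cO_Y$. Let $X_0$ be the corresponding flag bundle. The dual of $E'\oplus\cO_Y$ is globally generated. So $\cO_Y(1)$ and the $\det F_j^*$ are globally generated on $X_0$, and their sum is ample. The anticanonical class is a combination of them with positive coefficients, as it is on $X$. Hence $X_0$ is Fano.

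The group $\C^\times$ acts non-trivially on $X_0$ and trivially on $Y$. On the other hand $\Autz(X)$ is simple and transitive on $X$, so it acts with finite kernel on the base of every contraction onto a variety of positive dimension. Therefore $X_0\not\cong X$.
\end{proof}

In case (1) the degeneration is $X_{2m}^\flat$. Case (2) with $J=\{1\}$ is the wonderful variety $9\mathsf B$ of \cite{Pe09}. For $J=\{1,\ldots,r-1\}$ the Picard number is one less than the rank. As far as we can see, for $r\geq4$ these varieties have to be added to the exceptions in the rigidity theorem of \cite{Li22}. No result of that paper is used here.

Theorem \ref{thm:main} shows that in type $\mathsf A$ the exceptional automorphism group of $\p^{2m-1}$ is the only source of non-rigidity. We do not know whether, in the other types, every Fano degeneration comes in a similar way from one of Demazure's three inclusions of groups. The degeneration in \cite{PP10} is of this kind, since it is equivariant under $\mathsf G_2\subset\mathsf{SO}_7$.

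\end{document}
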